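\documentclass[11pt]{amsart}

\usepackage{amssymb,cite,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\subgrp}[1]{\langle #1 \rangle}
\newcommand{\set}[1]{\left\{ #1 \right\}}
\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\ol}[1]{\overline{#1}}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\opH}{H}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\sdim}{sdim}
\DeclareMathOperator{\soc}{soc}
\DeclareMathOperator{\StMod}{StMod}
\DeclareMathOperator{\stmod}{stmod}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\tr}{tr}

\newcommand{\sHom}{\underline{\Hom}}
\newcommand{\Hhat}{\widehat{\opH}}

\newcommand{\A}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Mr}{\mathbb{M}_r}
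\renewcommand{\Pr}{\mathbb{P}_r}
\newcommand{\Pone}{\mathbb{P}_1}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\Gar}{\G_{a(r)}}
\newcommand{\Gaone}{\G_{a(1)}}
\newcommand{\Gam}{\G_a^-}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}

\newcommand{\zero}{\ol{0}}
\newcommand{\one}{\ol{1}}

\numberwithin{equation}{subsection}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

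\title[Endotrivial modules and constant Jordan types]{Endotrivial modules and constant Jordan types for finite group schemes and unipotent supergroup schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that the group of endotrivial modules is finitely generated for every finite group scheme and for every finite unipotent supergroup scheme. This answers a question of Carlson and Nakano. In the infinitesimal case, we identify the rank of this group with the Picard number of the projectivized cohomological spectrum. We then prove the conjectures of Rickard and of Suslin on the block sizes of a module of constant Jordan type. All of these results come from the vector bundles obtained by restricting a module along a projective family of $\pi$-points.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}

Let $G$ be a finite group scheme over a field $k$ of characteristic $p > 0$. Much of what is known about a $G$-module $M$ is learned by restricting $M$ to very small subalgebras of the group algebra $kG$. For $G$ infinitesimal, Suslin, Friedlander, and Bendel \cite{SFB} showed that the one-parameter subgroups $\Gar \to G$ parametrize the cohomological spectrum $\abs{G}$, and that they compute the support variety of $M$. Friedlander and Pevtsova \cite{FP05,FP07} extended this description to all finite group schemes by means of $\pi$-points. For supergroup schemes, Drupieski and Kujawa \cite{DK19} proposed replacing $\Gar$ by a supergroup $\Mr$, and replacing the test algebra $k[u]/\subgrp{u^p}$ by the hypersurface ring $\Pone = k[u,v]/\subgrp{u^p+v^2}$. Their program was carried out for unipotent supergroup schemes in \cite{DK21} and in the work of Benson, Iyengar, Krause, and Pevtsova (BIKP) \cite{BIKP21a,BIKP21b,BIKP22}.

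A support variety records only whether each restriction of $M$ is stably zero. This paper concerns two classes of modules about which it says almost nothing. The first consists of the \emph{endotrivial} modules, those $M$ for which $\End_k(M)$ is the direct sum of $k$ and a projective module. They are the invertible objects of the stable module category, and their stable isomorphism classes form an abelian group $T(G)$. For finite groups they were introduced by Dade \cite{Dade}. Puig \cite{Puig} proved that $T(G)$ is finitely generated for a finite $p$-group, from which the case of a general finite group follows; Alperin \cite{Alperin} computed the rank for $p$-groups, and Carlson and Th\'evenaz \cite{CT04,CT05} completed the classification in that case. Carlson and Nakano \cite{CN11,CN12} asked whether $T(G)$ is finitely generated for every finite group scheme. They computed $T(G)$ in several families, including Frobenius kernels of Borel subgroups, and showed that there are only finitely many endotrivial modules of each dimension. Benson and Carlson \cite{BC} treated nilpotent restricted Lie algebras for $p \geq 5$. As far as we know, the general question has remained open, even for restricted Lie algebras.

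Our first main result, Theorem \ref{theorem:fg}, is that $T(G)$ is finitely generated for every finite group scheme $G$, and also for every finite unipotent supergroup scheme. For $G$ infinitesimal we show in Theorem \ref{theorem:rank} that
	\[
	T(G) \otimes \Q \cong \Pic\left( \Proj H(G,k) \right) \otimes \Q,
	\]
and that the rank of $T(G)$ is the Picard number of $\Proj H(G,k)$. Balmer \cite{BalmerPic} constructed an injection from the right side to the left side, and showed that it is bijective for finite groups. As consequences we obtain an analogue of Alperin's formula for infinitesimal unipotent group schemes, and a restriction on which projective varieties can occur as cohomological spectra.

The second class consists of the modules of \emph{constant Jordan type}, introduced by Carlson, Friedlander, and Pevtsova \cite{CFP}. The basic problem about them is to decide which Jordan types occur. Let $M$ be such a module for an elementary abelian $p$-group of rank at least two, and let $a_i$ be its number of Jordan blocks of size $i$. In Corollary \ref{corollary:conjectures} we prove the implications
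	\begin{align*}
	a_j = 0 \quad &\Longrightarrow \quad p \text{ divides } a_{j+1} + \cdots + a_p & &(1 \leq j \leq p-1), \\
	a_{j-1} = a_{j+1} = 0 \quad &\Longrightarrow \quad a_j = 0 & &(2 \leq j \leq p-1).
	\end{align*}
The first was conjectured by Rickard and the second by Suslin; see \cite[\S9]{CFP} and \cite{BensonBook}. Earlier results toward them include Benson's proof of Rickard's conjecture for $j = 1$ \cite{Benson14}, and the work of Benson \cite{Benson10} and Baland \cite{Baland} on modules with one or two nonprojective blocks.

Both problems are approached by restricting $M$ along a whole projective family of $\pi$-points at once. The idea of extracting vector bundles from such a family is due to Friedlander and Pevtsova \cite{FP11}; see also \cite{BP}. The families we use for endotrivial modules are built from the universal homomorphisms of \cite{SFB} and \cite[\S2.4]{DK19}. Puig's proof for finite groups rests on restriction to the finitely many elementary abelian subgroups. A group scheme has continuous families of elementary subgroups, and our substitute for restriction is a homomorphism from a subgroup of $T(G)$ of index at most two to the N\'eron--Severi group of the parameter space. The main new ingredient is Theorem \ref{theorem:estimate}, which bounds the dimension of any module without projective summands in terms of coherent cohomology on that space. It implies that the homomorphism has finite kernel. We do not determine this kernel, and we do not treat supergroup schemes that are neither purely even nor unipotent.

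\subsection{Organization of the paper}

Section \ref{section:families} sets up the geometry. In Section \ref{subsection:periodic} we study a periodic complex attached to a $\Pone$-module, and in Sections \ref{subsection:standard} and \ref{subsection:universal} we spread this complex out over a smooth projective variety. The dimension estimate is proved in Section \ref{subsection:estimate}.

In Section \ref{section:endotrivial} we turn to endotrivial modules. After establishing their rigidity in Section \ref{subsection:rigidity}, we attach line bundles to them in Section \ref{subsection:linebundles}, prove finite generation in Section \ref{subsection:fg}, and compute the rank in Section \ref{subsection:rank}. Section \ref{section:jordan} contains the proofs of the conjectures of Rickard and Suslin, and can be read independently of Sections \ref{section:families} and \ref{section:endotrivial}.

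\subsection{Conventions} \label{subsection:conventions}

Except in Theorem \ref{theorem:fg}, the field $k$ is algebraically closed. Varieties are reduced, but need not be irreducible or connected. We write $V^\#$ for the linear dual of $V$. Throughout, $G$ is one of the following:
	\begin{itemize}
	\item (the \emph{even case}) a finite $k$-group scheme. Modules are then ordinary modules, regarded as purely even superspaces.
	\item (the \emph{super case}) a finite unipotent $k$-supergroup scheme, with $p \geq 3$. Modules are then supermodules, and homomorphisms are even.
	\end{itemize}
Modules may be infinite-dimensional. The $G$-modules are the modules over a finite-dimensional self-injective algebra, namely $kG$ in the even case and $kG \rtimes \Z/2\Z$ in the super case. We write $\StMod(G)$ for the stable module category, $\sHom$ for its morphisms, and $\stmod(G)$ for the subcategory of finite-dimensional modules.

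We assume that the trivial module is not projective, since otherwise the stable category is zero. The superdimension $\sdim M = \dim M_{\zero} - \dim M_{\one}$ is always regarded as an element of $k$. If $\sdim M \neq 0$, then $k$ is a direct summand of $M \otimes M^\#$. So finite-dimensional projective modules have superdimension $0$, and endotrivial modules, which are finite-dimensional by convention, have superdimension $\pm 1$. The classes of superdimension $1$ form a subgroup $T_+(G) \subseteq T(G)$ of index at most two. An endotrivial module has exactly one nonprojective indecomposable summand, because its stable endomorphism ring is $k$. Set
	\[
	H(G,k) = \opH^{\textup{ev}}(G,k)_{\zero} \oplus \opH^{\textup{odd}}(G,k)_{\one} \quad \text{and} \quad \bP(G) = \Proj H(G,k).
	\]

Fix an integer $r \geq 1$ such that the identity component $G^0$ has height $\leq r$. As in \cite{DK19,DK21}, let
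	\[
	\Pr = k[u_0,\ldots,u_{r-1},v]/\subgrp{u_0^p,\ldots,u_{r-2}^p,u_{r-1}^p+v^2},
	\]
with each $u_i$ even and $v$ odd. This is a graded Hopf superalgebra with $\deg u_i = 2p^i$ and $\deg v = p^r$. The element $v$ is primitive. If $0 \leq \ell < p^r$ has base-$p$ digits $\ell_i$ and $\gamma_\ell = \prod_i u_i^{\ell_i}/\ell_i!$, then
	\begin{equation} \label{eq:coproduct}
	\Delta(\gamma_\ell) = \textstyle \sum_{i+j=\ell} \gamma_i \otimes \gamma_j.
	\end{equation}
For $r=1$ we write $u = u_0$. \emph{In the even case we set $v = 0$}, so that $\Pr$ means the group algebra of $\Gar$, and $\Pone$ means $k[u]/\subgrp{u^p}$.

Let $V_r(G)$ be the variety of Hopf superalgebra homomorphisms $\nu: \Pr \to kG^0$. The images of the generators embed it as a closed subvariety of an affine space, and the grading on $\Pr$ makes it into a cone with positive weights. The vertex $0$ is the trivial homomorphism. In the even case $V_r(G)$ is the variety of one-parameter subgroups of \cite{SFB}, and in the super case it is the variety of homomorphisms $\Mr \to G^0$ of \cite{DK19}.

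\section{Families of homomorphisms} \label{section:families}

\subsection{A periodic complex} \label{subsection:periodic}

Let $K/k$ be a field extension. A $\Pone$-module over $K$ is a $K$-superspace $Z$ with commuting operators $u$ and $v$, even and odd respectively, such that $u^p+v^2 = 0$. We call $Z$ \emph{nilpotent} if $u$ is nilpotent. Define a complex $C^\bullet(Z)$, indexed by $\Z$, by
	\begin{equation} \label{eq:complex}
	C^n(Z) = Z_{\ol{n}} \oplus Z_{\ol{n+1}}, \qquad d(z,z') = (vz + u^{p-1}z', \, uz - vz').
	\end{equation}
Write $\Hhat^n(Z)$ for its cohomology. In the even case the differentials are alternately $u$ and $u^{p-1}$. A nilpotent module $Z$ has finite flat dimension if and only if $C^\bullet(Z)$ is acyclic; in the super case this is proved in \cite[\S3]{BIKP21b}.

If $Z$ is finite-dimensional, then the number
	\[
	\beta(Z) = \beta(Z;u,v) := \dim \Hhat^n(Z) = \dim Z - \rank d^0 - \rank d^1
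	\]
does not depend on $n$. It is upper semicontinuous in $(u,v)$, and it is unchanged by the \emph{rescaling} $(u,v) \mapsto (\zeta^2 u, \zeta^p v)$ for $\zeta \in K^\times$. If $v = 0$, it is the number of Jordan blocks of $u$ of size less than $p$.

We need two operations on $0$-cocycles. Let $(z,z') \in C^0(Z)$ and $(w,w') \in C^0(Z')$ be cocycles, and let $u$ and $v$ act on $Z \otimes Z'$ as primitive elements. Set
	\begin{align}
	\sigma(z,z') &= (-u^{p-2}z', \, z) \in C^1(Z), \label{eq:sigma} \\
	\mu\big( (z,z'),(w,w') \big) &= \big( z \otimes w + f \cdot (z' \otimes w'), \, z' \otimes w + z \otimes w' \big) \in C^0(Z \otimes Z'). \label{eq:mu}
	\end{align}
Here $f$ is the polynomial $(X_2^{p-1} - X_1^{p-1})/(X_1+X_2)$ evaluated at $X_1 = u \otimes 1$ and $X_2 = 1 \otimes u$. In the even case $z' = w' = 0$. Both expressions are cocycles. For \eqref{eq:mu} this follows from the relations $vz = -u^{p-1}z'$ and $vz' = uz$, their analogues for $(w,w')$, and the identities
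	\[
	X_1^{p-1} + X_2 f = (X_1+X_2)^{p-1} = X_2^{p-1} - X_1 f.
	\]

\begin{lemma} \label{lemma:local}
Let $Z$ and $Z'$ be finite-dimensional nilpotent $\Pone$-modules over $K$.
	\begin{enumerate}
	\item \label{item:nonzero} If $\sdim Z \neq 0$, then $\beta(Z) \geq 1$.
	\item \label{item:kunneth} Suppose $\beta(Z) = \beta(Z') = 1$ and $\sdim Z = \sdim Z' = 1$. Then $\sigma$ and $\mu$ induce isomorphisms
		\[
		\Hhat^0(Z) \cong \Hhat^1(Z) \quad \text{and} \quad \Hhat^0(Z) \otimes \Hhat^0(Z') \cong \Hhat^0(Z \otimes Z').
		\]
	\end{enumerate}
\end{lemma}

\begin{proof}
Let $\cS$ be the stable category of Gorenstein projective $\Pone$-modules over $K$. By \cite[\S3]{BIKP21b}, Gorenstein projective approximation is a tensor functor from $\Pone$-modules to $\cS$ that kills the modules of finite projective dimension, and inflation induces a tensor equivalence from the stable category of ungraded $K[u]/\subgrp{u^p}$-modules to $\cS$. In the even case these statements are trivial.

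Let $W$ be the module generated by a universal $0$-cocycle. Then $C^\bullet(Z)$ is obtained by applying $\Hom(-,Z)$ to a complete resolution of $W$. In the even case $W = K$. In the super case $W$ is the ideal $\subgrp{v,u}$ with its parities reversed, and the map $W \to K$ given by the cocycle $(1,0)$ has the free module $\subgrp{u}$ as its kernel. So in either case $W \to K$ is an isomorphism in $\cS$, and $\Hhat^n(Z) = \Hom_{\cS}(K,Z[n])$.

It follows that $Z$ is isomorphic in $\cS$ to a sum of $\beta(Z)$ Jordan blocks of sizes between $1$ and $p-1$. Tensor functors preserve categorical dimensions, so the sum of these sizes is equal in $k$ to $\sdim Z$. This proves \eqref{item:nonzero}, and shows that in \eqref{item:kunneth} both $Z$ and $Z'$ are isomorphic in $\cS$ to $K$. Then generators of $\Hhat^0(Z)$ and $\Hhat^0(Z')$ are represented by homomorphisms $W \to Z$ and $W \to Z'$ that are isomorphisms in $\cS$. The operations $\sigma$ and $\mu$ are natural, so they are determined by their values on the universal cocycle. This shows that they pass to cohomology, and reduces \eqref{item:kunneth} to the nonvanishing of those values in $\Hhat^1(W)$ and $\Hhat^0(W \otimes W)$. The nonvanishing is clear after applying $W \to K$.
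\end{proof}

The next lemma is a variant, for $\Pone$, of the invariance of maximal Jordan types proved by Friedlander, Pevtsova, and Suslin \cite[\S1]{FPS}.

\begin{lemma} \label{lemma:perturb}
Let $Z$ be a finite-dimensional nilpotent $\Pone$-module over $K$ with $\sdim Z \neq 0$ and $\beta(Z;u,v) = 1$. Let $b$ and $b'$ be even nilpotent operators on $Z$ that commute with each other and with $u$ and $v$, and suppose $b^p = 0$. Then $\beta(Z;u+bb',v) = 1$.
\end{lemma}

\begin{proof}
Consider the complex $C^\bullet(Z[[t]])$ formed with the operators $(u+tb,v)$. Its cohomology has dimension $1$ at $t=0$, and has dimension at least $1$ over $K((t))$ by Lemma \ref{lemma:local}\eqref{item:nonzero}. So each differential has the same rank at the two points of $\operatorname{Spec} K[[t]]$, and each cohomology module is free of rank one over $K[[t]]$. The nilpotent operator $b'$ must act on it as zero. Hence $t-b'$ acts injectively on each cohomology module, with one-dimensional cokernel. Now take the long exact sequence in cohomology of
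	\[
	0 \to Z[[t]] \xrightarrow{t-b'} Z[[t]] \to Z \to 0,
	\]
and observe that $u+tb$ acts on the quotient as $u+bb'$.
\end{proof}

\subsection{Standard points} \label{subsection:standard}

For each elementary abelian $p$-subgroup $E \subseteq G(k)$, including the trivial subgroup, fix a basis $g_1,\ldots,g_s$. Let
	\[
	V_E = \set{ (\nu,c) \in V_r(G) \times \A^s : \text{the image of $\nu$ commutes with $E$} }.
	\]
We make $V_E$ into a cone by giving each coordinate $c_i$ the weight $2p^{r-1}$.

\begin{definition}[Standard points]
Let $K$ be an algebraically closed extension of $k$. A \emph{standard point} of $G$ over $K$ is a pair of elements of $KG$ of the form
	\[
	u = \nu(u_{r-1}) + \textstyle \sum_{i=1}^s c_i(g_i-1), \qquad v = \nu(v),
	\]
where $0 \neq (\nu,c) \in V_E(K)$ for some $E$.
\end{definition}

These elements commute and satisfy $u^p+v^2 = 0$. So a standard point makes $M_K = M \otimes_k K$ into a nilpotent $\Pone$-module, for each $G$-module $M$. We will use the fact that a finite-dimensional local commutative Hopf algebra over $K$ is isomorphic as an algebra to
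	\begin{equation} \label{eq:structure}
	K[[s_1,\ldots,s_n]]/\subgrp{s_1^{p^{e_1}},\ldots,s_n^{p^{e_n}}}
	\end{equation}
for some integers $e_i \geq 1$; see \cite[\S14.4]{Waterhouse}.

\begin{lemma} \label{lemma:standard}
Let $(u,v)$ be a standard point over $K$. Let $A \subseteq KG$ be the subalgebra generated by the $\nu(u_i)$ and by those $g_i$ for which $c_i \neq 0$, and let $\fm$ be its augmentation ideal.
	\begin{enumerate}
	\item \label{item:subgroup} The algebra $A$ is a local commutative Hopf subalgebra of $KG$, and $A+Av$ is a Hopf subsuperalgebra. If $v \neq 0$, then $A + Av \cong A[v]/\subgrp{v^2+u^p}$.
	\item \label{item:generator} Either $u \notin \fm^2$, or else $A = K$, $u = 0$, and $v \neq 0$.
	\item \label{item:coproduct} The element $v$ is primitive, and $\Delta(u) - u \otimes 1 - 1 \otimes u$ is a sum of terms $b \otimes b'$ with $b,b' \in A$ and $b^p = (b')^p = 0$.
	\end{enumerate}
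\end{lemma}

\begin{proof}
The algebra $A$ is generated by commuting nilpotent elements, and it is a Hopf subalgebra by \eqref{eq:coproduct}. A finite-dimensional cocommutative Hopf superalgebra is free over each Hopf subsuperalgebra. So the odd part $Av$ of $A+Av$ is zero or free of rank one over $A$, which proves \eqref{item:subgroup}.

Suppose $u \in \fm^2$. Projecting onto the group algebra of $G(k)$ shows that $c = 0$, so $u = \nu(u_{r-1})$. The Verschiebung of $A$ is a ring endomorphism that preserves $\fm$, and by \eqref{eq:coproduct} it sends $\nu(u_i)$ to $\nu(u_{i-1})$. Then all generators of $\fm$ lie in $\fm^2$, so $\fm = 0$. Since $(\nu,c) \neq 0$, we must have $v \neq 0$. This proves \eqref{item:generator}.

Finally, \eqref{item:coproduct} holds because the terms in question are multiples of $(g_i-1) \otimes (g_i-1)$, or of $\nu(\gamma_i) \otimes \nu(\gamma_j)$ with $0 < i,j < p^{r-1}$.
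\end{proof}

The following is a restatement of the known detection theorems. It is the one place where we make essential use of the hypothesis that $G$ is purely even or unipotent.

\begin{theorem}[Friedlander--Pevtsova, BIKP] \label{theorem:detection}
A $G$-module $M$, of any dimension, is projective if and only if $C^\bullet(M_K)$ is acyclic for every algebraically closed extension $K/k$ and every standard point of $G$ over $K$.
\end{theorem}

\begin{proof}
For the forward implication it suffices to consider the module $A+Av$. If $v \neq 0$, then it is obtained from $A$ by base change along the flat map $K[u] \to \Pone \otimes_k K$, so it has finite flat dimension. If $v = 0$, then all of the exponents $e_i$ in \eqref{eq:structure} are $1$, and $u \notin \fm^2$, so $A$ is free over $K[u]/\subgrp{u^p}$.

For the converse, recall that an elementary subgroup of $G_K$ has the form $H = H^0 \times E$, where $E \subseteq G(k)$ is elementary abelian and $KH^0$ is a quotient of $\Pr \otimes_k K$. A $\pi$-point of $H$ is an algebra map $\alpha: \Pone \otimes_k K \to KH$ of finite flat dimension. The radical of the kernel of the induced map in cohomology is a closed point of $\bP(H)$. We use the following results:
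	\begin{itemize}
	\item[(a)] If $M$ is not projective, then for some $K$, $H$, and $\alpha$ as above, $\alpha^* M_K$ has infinite flat dimension.
	\item[(b)] Whether $\alpha^* M_K$ has infinite flat dimension depends only on the point of $\bP(H)$ that $\alpha$ defines.
	\end{itemize}
In the even case these are proved in \cite{FP05,FP07,BIKP18}, and in the super case in \cite{BIKP21a,BIKP21b}; both cases are summarized in \cite{BIKP22}.

It remains to see that standard points account for all closed points of $\bP(H)$. By the K\"unneth formula, $\abs{H} = \abs{H^0} \times \A^s$. Projecting onto the two factors of $H$ shows that the standard point attached to $(\nu,c) \in V_r(H^0) \times \A^s$ defines the point $(\Psi(\nu),c_1^p,\ldots,c_s^p)$, for suitable coordinates on $\A^s$. Here $\Psi: V_r(H^0) \to \abs{H^0}$ is the map shown to be a homeomorphism in \cite[Theorem 5.2]{SFB} and \cite[Corollaries 3.1.2 and 3.5.5]{DK19}. In particular, it is surjective.
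\end{proof}

\subsection{The universal complex} \label{subsection:universal}

\begin{proposition} \label{proposition:family}
There exist a smooth projective variety $Y$, a line bundle $\cO_Y(1)$, and sections
	\[
	u \in kG_{\zero} \otimes \opH^0(Y,\cO_Y(2)) \quad \text{and} \quad v \in kG_{\one} \otimes \opH^0(Y,\cO_Y(p))
	\]
with the following property. For each algebraically closed extension $K/k$, the values of $(u,v)$ at the $K$-points of $Y$ are precisely the standard points of $G$ over $K$, up to rescaling.
\end{proposition}

\begin{proof}
On the cone $V_E$, the $kG$-valued functions $u$ and $v$ are homogeneous of weights $2p^{r-1}$ and $p^r$. For each coordinate function, of weight $e$ say, adjoin an $e$-th root. This gives a finite surjection onto $V_E$ from the affine cone over a projective variety $Y_E$, on which $u$ and $v$ become sections of $kG \otimes \cO(2p^{r-1})$ and $kG \otimes \cO(p^r)$. By de Jong's theorem \cite{deJong}, there is a smooth projective variety $Y$ that surjects onto $\coprod_E Y_E$. Let $\cO_Y(1)$ be the pullback of $\cO(p^{r-1})$.
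\end{proof}

We fix the variety $Y$ just constructed. The bundle $\cO_Y(1)$ need not be ample.

\begin{definition}[Universal complex]
Given a $G$-module $M$, let $\cC^\bullet(M)$ be the complex of locally free sheaves on $Y$ with
	\[
	\cC^n(M) = \big( M_{\ol{n}} \otimes \cO_Y(np) \big) \oplus \big( M_{\ol{n+1}} \otimes \cO_Y(np-p+2) \big),
	\]
and with the differential \eqref{eq:complex}. Write $\cH^n(M)$ for its cohomology sheaves.
\end{definition}

The fibers of $\cC^\bullet(M)$ are the complexes of Theorem \ref{theorem:detection}, and
	\begin{equation} \label{eq:periodicity}
	\cH^{n+2}(M) \cong \cH^n(M)(2p).
	\end{equation}
The functor $\cC^\bullet$ is exact and preserves direct sums. A complex of vector bundles with acyclic fibers is acyclic, so $\cC^\bullet$ takes projective modules to acyclic complexes.

\subsection{A dimension estimate} \label{subsection:estimate}

In this section we turn Theorem \ref{theorem:detection} into a quantitative statement about finite-dimensional modules. For this it matters that the theorem holds for infinite-dimensional ones.

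\begin{theorem} \label{theorem:estimate}
There exist a constant $\kappa$ and a vector bundle $\cN$ on $Y$ such that
	\[
	\dim M \leq \kappa \sum_{i \geq 0} \dim \opH^i\big( Y, (\cH^0(M) \oplus \cH^1(M)) \otimes \cN \big)
	\]
for every finite-dimensional $G$-module $M$ that has no nonzero projective summand.
\end{theorem}

\begin{proof}
Embed $Y$ in a projective space with coordinates $x_0,\ldots,x_m$. Let $\cV$ be the restriction of the hyperplane bundle, and set $\cN_0 = \bigoplus_{i=0}^m \cV^{\otimes i}$. For an arbitrary $G$-module $M$, let $F^n(M)$ be the $n$-th cohomology of the total \v{C}ech complex of $\cC^\bullet(M) \otimes \cN_0$, formed with respect to the affine open sets $\set{x_j \neq 0}$. Since the cover is finite, there is a convergent spectral sequence
	\begin{equation} \label{eq:hyper}
	\opH^i(Y,\cH^j(M) \otimes \cN_0) \Rightarrow F^{i+j}(M).
	\end{equation}
So $F^n(M)$ is finite-dimensional if $M$ is, and is zero if $M$ is projective. The functors $F^n$ preserve direct sums, and they take short exact sequences to long exact sequences. Thus $F^0$ is a homological functor on $\StMod(G)$ that preserves coproducts, and $F^n(M) \cong F^0(\Omega^{-n}M)$.

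First we show that if $F^n(M) = 0$ for all $n$, then $M$ is projective. By assumption, $\cC^\bullet(M) \otimes \cV^{\otimes i}$ has no \v{C}ech hypercohomology for $0 \leq i \leq m$. The Koszul complex on $x_0,\ldots,x_m$ is locally split and involves $m+2$ consecutive powers of $\cV$, so by induction the same holds for all $i \geq 0$. Taking the direct limit along multiplication by $x_j$, we find that the complex of sections of $\cC^\bullet(M)$ over $\set{x_j \neq 0}$ is acyclic. Hence $\cC^\bullet(M)$ is an acyclic complex of flat $\cO_Y$-modules. Since $Y$ is smooth, the residue field of each of its local rings has a finite free resolution. So the fiber of $\cC^\bullet(M)$ at each point of $Y$, closed or not, is acyclic. Then $M$ is projective by Theorem \ref{theorem:detection}.

Next we show that there is a finite-dimensional module $B$ such that
	\begin{equation} \label{eq:represent}
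	F^0(M)^\# \cong \sHom(B,M)^\# \quad \text{for all $G$-modules $M$.}
	\end{equation}
We use Brown representability, Auslander--Reiten duality, and Neeman's theorem on compact generators; see \cite{Krause}. Observe that if $M$ has no nonzero projective summand and $S$ is simple, then
	\begin{equation} \label{eq:socle}
	\Hom_G(S,M) = \sHom(S,M).
	\end{equation}
Indeed, a nonzero map $S \to M$ that factors through a projective module extends to an embedding of the injective hull of $S$. Now by Brown representability, $F^0(-)^\# \cong \sHom(-,B')$ for some module $B'$, which we may take to have no nonzero projective summand. By \eqref{eq:socle} the socle of $B'$ is finite-dimensional, and hence so is $B'$. Auslander--Reiten duality provides an autoequivalence $\Sigma$ of $\stmod(G)$ such that $\sHom(B,M)^\# \cong \sHom(M,\Sigma B)$ for all finite-dimensional $B$ and arbitrary $M$. Then $B = \Sigma^{-1}B'$ satisfies \eqref{eq:represent}.

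The previous two paragraphs show that $B$ is a compact generator of $\StMod(G)$. So the thick subcategory that it generates is all of $\stmod(G)$. Consider the modules $X \in \stmod(G)$ for which there exists a constant $\kappa_X$ such that
	\[
	\dim \sHom(X,M) \leq \kappa_X \sum_{\abs{n} \leq \kappa_X} \dim F^n(M)
	\]
for all finite-dimensional $M$. They form a thick subcategory that contains $B$, so they include the finitely many simple modules. If $M$ has no nonzero projective summand, then \eqref{eq:socle} now bounds the length of $\soc M$ by a constant multiple of such a sum. Since $M$ embeds in the injective hull of its socle, the same is true of $\dim M$. The theorem follows from \eqref{eq:hyper} and \eqref{eq:periodicity}, with $\cN$ the direct sum of finitely many twists of $\cN_0$.
\end{proof}

\section{Endotrivial modules} \label{section:endotrivial}

\subsection{Rigidity} \label{subsection:rigidity}

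In the even case, the last assertion of the next lemma is the theorem of Carlson and Nakano \cite{CN12}.

\begin{lemma} \label{lemma:rigid}
Let $X$ be the variety of $G$-module structures on a fixed superspace $k^{m|n}$. Then the $(GL_m \times GL_n)$-orbit of each endotrivial module is open in $X$. In particular, there are only finitely many isomorphism classes of endotrivial $G$-modules of each dimension.
\end{lemma}

\begin{proof}
Composing with the determinant, or in the super case with the Berezinian, gives a morphism from $X$ to the finite scheme of characters of $G$. Since $X$ is reduced, this morphism is locally constant. Let $M \in X$ be endotrivial. A tangent vector to $X$ at $M$ is a first-order deformation of $M$, so it defines an even class $e \in \opH^1(G,\End_k(M))$. The induced deformation of the Berezinian has class $\str(e) \in \opH^1(G,k)$, where $\str$ is the supertrace. Thus $\str(e) = 0$.

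Since $\sdim M \neq 0$, we have $\End_k(M) = k \oplus \ker(\str)$, and $\ker(\str)$ is projective by the Krull--Schmidt theorem. Hence $e = 0$, which means that the tangent vector is tangent to the orbit. So $X$ and the smooth orbit of $M$ have the same tangent space at $M$, and the orbit is open. A noetherian space has only finitely many pairwise disjoint nonempty open sets, which gives the last assertion.
\end{proof}

In the even case the following proposition is part of \cite[Theorem 5.6]{CFP}. We deduce it from rigidity, so as to cover the super case as well.

\begin{proposition} \label{proposition:beta}
Let $M$ be an endotrivial $G$-module. Then $\beta(M;u,v) = 1$ for every standard point $(u,v)$ over $k$.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:local}\eqref{item:nonzero}, it suffices to show that $\beta(M;u,v) \leq 1$. Let $A$ be as in Lemma \ref{lemma:standard}, and let $H$ be the subgroup of $G$ with $kH = A+Av$. The restriction of $M$ to any subgroup of $H$ is endotrivial. If $A = k$, then $H = \Gam$. In that case $M$ restricts to the sum of a one-dimensional module and a free module, and the claim is clear.

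So we may assume that $u \notin \fm^2$. The nontrivial unipotent group scheme with group algebra $A$ has a subgroup of order $p$. Write its group algebra as $k[z]/\subgrp{z^p} \subseteq A$. Then $z$ has exactly one nonprojective Jordan block on $M$, so $\beta(M;z,0) = 1$.

Since $u \notin \fm^2$, a change of coordinates in \eqref{eq:structure} gives a presentation $A = k[[s_1,\ldots,s_n]]/I$ in which $s_1$ maps to $u$ and $I$ is generated by $p$-th powers. For $t \in k$, consider the map $k[[s_1,\ldots,s_n]] \to A$ that sends $s_1$ to $u+tz$ and sends each other $s_i$ to its class in $A$. It agrees with the quotient map modulo $z$, and $z^p = 0$, so the two maps agree on $p$-th powers. Hence it induces an algebra endomorphism $\phi_t$ of $A$ that fixes $u^p$. By Lemma \ref{lemma:standard}\eqref{item:subgroup}, $\phi_t$ extends to an algebra endomorphism of $kH$ that fixes $v$.

The $H$-modules $\phi_t^* M$ form a family over $\A^1$ with $\phi_0^* M = M$. By Lemma \ref{lemma:rigid} applied to $H$, all but finitely many of them are isomorphic to $M$. So for all but finitely many $\zeta \in k^\times$,
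	\[
	\beta(M;u,v) = \beta(M;u+\zeta^{-2}z,v) = \beta(M;z+\zeta^2 u,\zeta^p v).
	\]
By semicontinuity, the right side is at most $\beta(M;z,0) = 1$ for general $\zeta$.
\end{proof}

\subsection{Line bundles} \label{subsection:linebundles}

Suppose a complex of vector bundles on a variety has fibers of the form \eqref{eq:complex}, with $\beta = 1$ at every closed point. Then $\rank d^0 + \rank d^1$ is constant, so by semicontinuity each differential has locally constant rank. Consequently the cocycles and coboundaries are subbundles, and the cohomology sheaves are line bundles whose formation commutes with base change. By Proposition \ref{proposition:beta}, this applies to $\cC^\bullet(M)$ when $M$ is endotrivial.

\begin{definition}
For an endotrivial module $M$ with $\sdim M = 1$, set $\cL(M) = \cH^0(M) \in \Pic(Y)$.
\end{definition}

\begin{proposition} \label{proposition:homomorphism}
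The map $\cL: T_+(G) \to \Pic(Y)$ is a group homomorphism, and $\cH^1(M) \cong \cL(M)(2)$ for each $M \in T_+(G)$.
\end{proposition}

\begin{proof}
The map is well defined because $\cC^\bullet$ takes projective modules to acyclic complexes. Formula \eqref{eq:sigma} defines a map from the bundle of $0$-cocycles, twisted by $\cO_Y(2)$, to the bundle of $1$-cocycles. By Lemma \ref{lemma:local}\eqref{item:kunneth} it induces an isomorphism on the cohomology of each fiber. Hence it induces an isomorphism $\cL(M)(2) \cong \cH^1(M)$.

Now let $M,M' \in T_+(G)$. Set $\omega = \Delta(u) - u \otimes 1 - 1 \otimes u$, a section of $kG \otimes kG \otimes \cO_Y(2)$. On $Y \times \A^1$, form the universal complex of the superspace $M \otimes M'$ using the operators
	\[
	u_t = u \otimes 1 + 1 \otimes u + t\omega \quad \text{and} \quad \Delta(v) = v \otimes 1 + 1 \otimes v.
	\]
By Lemma \ref{lemma:standard}\eqref{item:coproduct}, these commute and satisfy $u_t^p + \Delta(v)^2 = 0$. At each closed point with $t = 0$ we have $\beta = 1$, by Lemma \ref{lemma:local}\eqref{item:kunneth}. At any other closed point, $t\omega$ is a sum of products $(b \otimes 1)(1 \otimes b')$ of commuting operators with vanishing $p$-th powers. Applying Lemma \ref{lemma:perturb} once for each summand, we get $\beta = 1$ there as well.

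So the cohomology in degree $0$ is a line bundle on $Y \times \A^1$ whose formation commutes with base change. At $t=1$ it restricts to $\cL(M \otimes M')$. At $t=0$, formula \eqref{eq:mu} and Lemma \ref{lemma:local}\eqref{item:kunneth} identify it with $\cL(M) \otimes \cL(M')$. These two restrictions are isomorphic, because $\Pic(Y \times \A^1) = \Pic(Y)$ for smooth $Y$.
\end{proof}

\subsection{Finite generation} \label{subsection:fg}

Let $\Pic^0(Y)$ be the group of algebraically trivial line bundles on $Y$. Recall that its elements are the fibers of a single line bundle on the product of $Y$ with a variety, and that the N\'eron--Severi group $\NS(Y) = \Pic(Y)/\Pic^0(Y)$ is finitely generated; see \cite{Kleiman}.

\begin{theorem} \label{theorem:finitekernel}
The homomorphism $T_+(G) \to \NS(Y)$ induced by $\cL$ has finite kernel.
\end{theorem}

\begin{proof}
Represent an element of the kernel by a module $M$ with no nonzero projective summand. By Theorem \ref{theorem:estimate} and Proposition \ref{proposition:homomorphism},
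	\[
	\dim M \leq \kappa \sum_{i \geq 0} \dim \opH^i\big( Y, \cL(M) \otimes (\cN \oplus \cN(2)) \big).
	\]
By the semicontinuity theorem, the right side is bounded as $\cL(M)$ ranges over $\Pic^0(Y)$. So there are only finitely many possibilities for $M$, by Lemma \ref{lemma:rigid}.
\end{proof}

\begin{theorem} \label{theorem:fg}
Let $k$ be any field of characteristic $p > 0$. Let $G$ be a finite $k$-group scheme, or let $p \geq 3$ and let $G$ be a finite unipotent $k$-supergroup scheme. Then $T(G)$ is a finitely generated abelian group.
\end{theorem}

\begin{proof}
If $k$ is algebraically closed, this follows from Theorem \ref{theorem:finitekernel}, since $T_+(G)$ has finite index in $T(G)$. In general, let $K$ be an algebraic closure of $k$. It suffices to show that $T(G) \to T(G_K)$ is injective.

Let $\Lambda$ be the self-injective algebra whose modules are the $G$-modules. A module has no nonzero projective summand if and only if it is annihilated by $\soc(\Lambda)$. The radical of $\Lambda_K$ contains that of $\Lambda$, so $\soc(\Lambda_K) \subseteq \soc(\Lambda)_K$. Hence if $M$ has no nonzero projective summand, then neither does $M_K$. If in addition the class of $M_K$ is trivial, then $M_K \cong K$, and so $M \cong k$.
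\end{proof}

\subsection{The rank in the infinitesimal case} \label{subsection:rank}

Write $\rho(X)$ for the Picard number of a projective $k$-scheme $X$, i.e., the rank of its group of line bundles modulo numerical equivalence.

\begin{theorem} \label{theorem:rank}
Let $G$ be an infinitesimal group scheme or an infinitesimal unipotent supergroup scheme. Then
	\[
	T(G) \otimes \Q \cong \Pic(\bP(G)) \otimes \Q \quad \text{and} \quad \rank T(G) = \rho(\bP(G)) = \rho\left( \Proj k[V_r(G)] \right).
	\]
\end{theorem}

\begin{proof}
Set $V = V_r(G)$ and $X = \Proj k[V]$. By \cite[Theorem 5.2]{SFB} and \cite[Theorem 5.1.3]{DK21}, there is a homomorphism $H(G,k) \to k[V]$, graded up to a rescaling of degrees, that has nilpotent kernel and whose image contains all $p^r$-th powers. So $X \to \bP(G)$ is a finite universal homeomorphism. It induces an isomorphism on Picard groups after inverting $p$ \cite[Lemma 1.4]{Keel}, and hence $\rho(X) = \rho(\bP(G))$.

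Since $G(k)$ is trivial, $Y$ was constructed from $V$ alone, and it maps onto $X$. For $M \in T_+(G)$, the complex $\cC^\bullet(M)$ comes from a $\G_m$-equivariant complex on $V - \set{0}$. By Proposition \ref{proposition:beta} and base change, $\cL(M)$ then comes from an equivariant line bundle on $V - \set{0}$. Let $N$ be a common multiple of the weights of $V$. Every stabilizer in $\G_m$ is contained in $\mu_N$, so the $N$-th power of that bundle descends to $X$. Thus $\cL(M)^{\otimes N}$ is pulled back from $X$. Algebraic and numerical equivalence on $Y$ agree up to torsion, so Theorem \ref{theorem:finitekernel} gives
	\begin{equation} \label{eq:upper}
	\rank T(G) \leq \rho(\bP(G)) \leq \dim_{\Q} \big( \Pic(\bP(G)) \otimes \Q \big).
	\end{equation}

For the opposite inequality we use Balmer's gluing theorem \cite{BalmerPic}: if $\mathcal{T}$ is a rigid, idempotent complete, $\Z/p\Z$-linear tensor triangulated category, then after inverting $p$ the Picard group of the ringed space $\operatorname{Spec} \mathcal{T}$ embeds in the group of invertible objects of $\mathcal{T}$. For $\mathcal{T} = \stmod(G)$ this ringed space is $\bP(G)$. The underlying space is identified by the classification of thick tensor ideals \cite{FP07,BIKP18,BIKP22}, and the structure sheaf by central localization \cite[\S3]{BalmerSSS}. So there is an injection $\Pic(\bP(G)) \otimes \Q \to T(G) \otimes \Q$. By \eqref{eq:upper} it is an isomorphism, and both inequalities there are equalities.
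\end{proof}

For a restricted Lie algebra, the theorem says that the rank of the group of endotrivial modules is the Picard number of the projectivized restricted nullcone. Read in the other direction, it constrains the geometry of the cohomological spectrum.

\begin{corollary}
Let $G$ be as in Theorem \ref{theorem:rank}. Then every numerically trivial line bundle on $\bP(G)$ has finite order, and every morphism from $\bP(G)_{\textup{red}}$ to an abelian variety is locally constant.
\end{corollary}

\begin{proof}
The first assertion is the second equality in \eqref{eq:upper}. It holds also for $\bP(G)_{\textup{red}}$, which has the same Picard group after inverting $p$. For the second assertion we may enlarge $k$ so that it is uncountable. Suppose a morphism to an abelian variety $J$ is nonconstant on some irreducible curve, with normalization $D$. Then the image of $\Pic^0(J) \to \Pic^0(D)$ is a nonzero abelian variety, so it has a point of infinite order. This point comes from a numerically trivial line bundle on $\bP(G)_{\textup{red}}$, a contradiction.
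\end{proof}

The next corollary applies to every nontrivial infinitesimal unipotent group scheme. It is the analogue of Alperin's formula \cite{Alperin} for finite $p$-groups.

\begin{corollary}
Let $G$ be as in Theorem \ref{theorem:rank}. Suppose $G$ has a central subgroup isomorphic to $\Gaone$, and let $x_0 \in \bP(G)$ be the point that it defines. Then the rank of $T(G)$ is the number of connected components of $\bP(G) - \set{x_0}$.
\end{corollary}

\begin{proof}
Let $z \in kG$ be a primitive generator of the group algebra of the central subgroup. For each scalar $t$ there is a homomorphism $\Pr \to k[z]/\subgrp{z^p}$ that sends $u_{r-1}$ to $tz$ and the other generators to $0$. Convolution with it changes $\nu(u_{r-1})$ to $\nu(u_{r-1}) + tz$, and fixes the other coordinates of $\nu \in V_r(G)$. So $k[V_r(G)] = R[t]$ for a graded ring $R$, and $X = \Proj k[V_r(G)]$ is a weighted projective cone over $X' = \Proj R$ with vertex $x_0$. The connected components of $X - \set{x_0}$ correspond to those of $X'$. Let $n$ be their number.

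The cone over an irreducible curve in $X'$ is the image of a ruled surface under a map that contracts a section, so it has Picard number one. Each irreducible curve in $X$ is a ruling or lies in such a cone, and any two points in a connected component of $X'$ are joined by a chain of curves. Hence $\rho(X) \leq n$. Conversely, for suitable $N$ the equation $t^N = 0$ defines a Cartier divisor on $X$ with $n$ connected components. Each component has positive degree on the rulings that meet it, and degree zero on all others. So $\rho(X) = n$.
\end{proof}

\section{Modules of constant Jordan type} \label{section:jordan}

\subsection{Pencils of commuting operators}

Let $x$ and $y$ be commuting nilpotent operators on a finite-dimensional vector space $M$. \emph{Throughout this section assume that $sx+ty$ has the same Jordan type for all nonzero $(s,t) \in k^2$}, and let $a_i$ be its number of Jordan blocks of size $i$.

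Let $U$ be the two-dimensional vector space on the symbols $x$ and $y$. Let $\bP^1$ be the variety of lines in $U$, with its tautological subbundle $\cO(-1) \subset U \otimes \cO$. Then $U \otimes \cO$ acts on the trivial bundle $\cM = M \otimes \cO$. We write $\theta$ for the action of a local generator of $\cO(-1)$. The subsheaves
	\[
	\cK^i = \ker(\theta^i) \quad \text{and} \quad \cI^i = \operatorname{im}(\theta^i)
	\]
do not depend on the choice of generator, and they are stable under $x$ and $y$. Since each $\theta^i$ has constant rank, they are subbundles whose formation commutes with passage to fibers; cf.\ \cite{FP11,BP}.

\begin{lemma} \label{lemma:blocks}
Locally on $\bP^1$, there is an isomorphism $\cM \cong \bigoplus_i (\cO[\theta]/\subgrp{\theta^i})^{\oplus a_i}$ of $\cO[\theta]$-modules.
\end{lemma}

\begin{proof}
Choose generators for the Jordan blocks in one fiber, and lift the generator of each block of size $i$ to a local section of $\cK^i$. The lifts define a map from the right side to $\cM$. It is an isomorphism on the chosen fiber, and hence on a neighborhood.
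\end{proof}

Let $\cA = \cO \oplus \cO(-1)$ be the sheaf of commutative algebras in which $\cO(-1)$ is an ideal of square zero. Locally $\cA = \cO[\theta]/\subgrp{\theta^2}$. Any $U$-stable subquotient of $\cM$ that is annihilated by $\theta^2$ is an $\cA$-module, on which $x$ and $y$ act by $\cA$-linear endomorphisms. The idea of the next proof is that a gap in the block sizes produces a subquotient that is locally free over $\cA$.

\begin{theorem} \label{theorem:pencil}
Let $j \geq 1$ be an integer.
	\begin{enumerate}
	\item \label{item:rickard} If $a_j = 0$, then $p$ divides $\sum_{i > j} a_i$.
	\item \label{item:suslin} If $j \geq 2$ is not divisible by $p$, and if $a_{j-1} = a_{j+1} = 0$, then $a_j = 0$.
	\end{enumerate}
\end{theorem}

\begin{proof}
For \eqref{item:rickard}, set $\cN = \cI^{j-1}/\cI^{j+1}$. In the decomposition of Lemma \ref{lemma:blocks}, a block of size less than $j$ contributes nothing to $\cN$, and a block of size greater than $j$ contributes one copy of $\cA$. So $\cN$ is a locally free $\cA$-module of rank $n = \sum_{i>j} a_i$, and its endomorphisms have traces in $\cA$. Consider the $\cO$-linear composite
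	\[
	U \otimes \cO \longrightarrow \mathcal{E}\!\mathit{nd}_{\cA}(\cN) \stackrel{\tr}{\longrightarrow} \cA \longrightarrow \cO(-1),
	\]
in which the last arrow is the projection. Since $\tr(\theta) = n\theta$, its restriction to the tautological subbundle is multiplication by $n$. But $\cO(-1)$ has no nonzero global sections, so the composite is zero. Hence $n = 0$ in $k$.

For \eqref{item:suslin}, set
	\[
	\cN = (\cK^2 \cap \cI^{j-2})/(\cK^2 \cap \cI^j).
	\]
A block of size at most $j-2$ contributes nothing to $\cI^{j-2}$. In a block of size at least $j+2$, the kernel of $\theta^2$ lies in the image of $\theta^j$, so again the contribution to $\cN$ is zero. A block of size $j$ contributes one copy of $\cA$. Thus $\cN$ is locally free of rank $a_j$ over $\cA$. Then $\cF = \theta \cN$ is a vector bundle of rank $a_j$, and $\theta$ induces an isomorphism
	\begin{equation} \label{eq:layers}
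	\cN/\cF \cong \cF(1)
	\end{equation}
that commutes with $x$ and $y$.

We claim that $x$ and $y$ annihilate $\cF$. It suffices to check this on the affine line where $\theta = x+ty$. There $\cF$ is generated locally by the classes of sections $\theta^{j-1}m$ with $\theta^j m = 0$. Since $y$ commutes with $\theta$, differentiating the last equation with respect to $t$ gives
	\[
	j \cdot y \theta^{j-1} m = -\theta^j \frac{dm}{dt}.
	\]
As $j$ is invertible in $k$, the section $y\theta^{j-1}m$ lies in $\cK^1 \cap \cI^j$, and so its class in $\cN$ is zero. Thus $y$ annihilates $\cF$, and so does $x = \theta - ty$.

By \eqref{eq:layers}, the operators $x$ and $y$ also annihilate $\cN/\cF$. So the action of $U$ on $\cN$ factors through a map
	\[
	U \otimes \cF(1) \cong U \otimes (\cN/\cF) \longrightarrow \cF.
	\]
This map is surjective, because its image contains $\theta \cN$. Suppose $\cF \neq 0$. Write $\cF$ as a direct sum of line bundles, and let $\cO(e)$ be a summand of least degree. Then $\cO(e)$ is a quotient of $U \otimes \cF(1)$, which is a sum of line bundles of degrees greater than $e$. This is impossible, so $a_j = 0$.
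\end{proof}

\subsection{The conjectures of Rickard and Suslin}

Let $G$ be a finite group scheme. A finite-dimensional $G$-module has \emph{constant Jordan type} if its restrictions along all $\pi$-points $K[u]/\subgrp{u^p} \to KG$ have the same Jordan type \cite{CFP}. This property and the type are unchanged by field extensions, so nothing is lost by our assumption that $k$ is algebraically closed.

\begin{corollary} \label{corollary:conjectures}
Let $G$ be a finite group scheme that has a subgroup isomorphic to one of
	\[
	\Z/p\Z \times \Z/p\Z, \quad \Z/p\Z \times \Gaone, \quad \Gaone \times \Gaone, \quad \text{or} \quad \G_{a(2)}.
	\]
Let $M$ be a $G$-module of constant Jordan type, with $a_i$ blocks of size $i$.
	\begin{enumerate}
	\item \textup{(Rickard's conjecture)} If $1 \leq j \leq p-1$ and $a_j = 0$, then $p$ divides $a_{j+1} + \cdots + a_p$.
	\item \textup{(Suslin's conjecture)} If $2 \leq j \leq p-1$ and $a_j \neq 0$, then $a_{j-1} \neq 0$ or $a_{j+1} \neq 0$.
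	\end{enumerate}
\end{corollary}

\begin{proof}
Each of the listed subgroups is abelian and unipotent, with group algebra $k[x,y]/\subgrp{x^p,y^p}$. For each nonzero $(s,t) \in k^2$, the map $u \mapsto sx+ty$ is a $\pi$-point. So Theorem \ref{theorem:pencil} applies.
\end{proof}

Some hypothesis on $G$ is needed: the simple restricted $\mathfrak{sl}_2$-modules have constant Jordan type for $p \geq 3$, and each consists of a single block. We conclude with a consequence for modules with few nonprojective blocks, which contains the main theorem of \cite{Benson10}.

\begin{corollary}
Let $G$ and $M$ be as in Corollary \ref{corollary:conjectures}, and suppose $a_1 + \cdots + a_{p-1} < p$. Then the set $\set{ 1 \leq i \leq p-1 : a_i \neq 0 }$ is the union of an initial segment and a final segment of $\set{1,\ldots,p-1}$, either of which may be empty.
\end{corollary}

\begin{proof}
Suppose $a_j = a_{j'} = 0$ with $1 \leq j < j' \leq p-1$. Applying the first part of Corollary \ref{corollary:conjectures} to $j$ and to $j'$ shows that $p$ divides $\sum_{j < i < j'} a_i$. This sum is less than $p$, so it is zero.
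\end{proof}

\end{document}
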